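# Symmetry and isolated singularities for $-\Delta_pu=u^q$ up to the critical exponent of the sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lin and Ma proved that positive homogeneous solutions of $-\Delta_pu=u^q$ in $\mathbb R^N\setminus\{0\}$ are radial when $p<N-1$ and $q$ is below the Sobolev exponent $q_*$ of $\mathbb S^{N-1}$. We replace homogeneity by an upper bound on a sequence of large annuli. For $q$ between the Sobolev exponent of $\mathbb R^N$ and $q_*$, we classify all isolated singularities with no growth assumption. In part of that range the global symmetry theorem also needs no assumption: for example, every positive solution of $-\Delta u=u^q$ in $\mathbb R^3$, $q>5$, is radial. At $q=q_*$ we find all positive homogeneous solutions explicitly.

## 1. Introduction

Let $N\ge2$, $1<p<N$ and $q>p-1$. A *solution* means a positive $C^1$ weak solution of
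$$-\Delta_pu=u^q. \tag{1}$$
Put $p'=p/(p-1)$ and
$$\alpha=\frac p{q+1-p},\qquad \beta=(\alpha+1)p=\alpha(q+1),\qquad \kappa=N-\alpha q,$$
$$q_0=\frac{N(p-1)}{N-p},\quad q_S=\frac{Np}{N-p}-1,\quad q_1=\frac{(N-1)(p-1)}{N-1-p},\quad q_*=\frac{(N-1)p}{N-1-p}-1,$$
with $q_1=q_*=\infty$ if $p\ge N-1$. Then
$$q>q_0\Leftrightarrow\kappa>0,\qquad q>q_S\Leftrightarrow\beta<N,\qquad q<q_1\Leftrightarrow\kappa<1,\qquad q<q_*\Leftrightarrow\beta>N-1 .$$
For $q>q_0$, the function $K|x|^{-\alpha}$ is a solution, where $K=(\alpha^{p-1}\kappa)^{1/(q+1-p)}$. More generally, $|x|^{-\alpha}\omega(x/|x|)$ is a solution exactly when $\omega>0$ solves
$$\operatorname{div}\big((\alpha^2\omega^2+|\nabla\omega|^2)^{\frac{p-2}2}\nabla\omega\big)-\alpha\kappa(\alpha^2\omega^2+|\nabla\omega|^2)^{\frac{p-2}2}\omega+\omega^q=0\quad\text{on }\mathbb S^{N-1}. \tag{2}$$

### Known results

Answering a question of Véron [18, p. 440], Lin and Ma [12] proved that positive solutions of (2) are constant if $1<p<N-1$ and $q_0<q<q_*$.

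For general $p$, solutions that need not be homogeneous are understood up to $q_S$.

* For $q_0<q<q_S$, Xu and Yang [19] proved that an isolated singularity is removable or asymptotic to $K|x|^{-\alpha}$. They also classified the solutions in $\mathbb R^N\setminus\{0\}$ that are comparable to $|x|^{-\alpha}$.
* In the same range, Esposito, Muglia, Sciunzi and Vuono [8] proved radial symmetry under an integrability condition at infinity.
* For $q=q_S$, Yang [20] proved radial symmetry of global singular solutions and local convergence to Fowler solutions.

For $p=2$ these results go back to Gidas–Spruck [9] and Caffarelli–Gidas–Spruck [4].

For $q_S<q<q_*$, the best results I know concern $p=2$ and *assume* $u\le C|x|^{-\alpha}$. Under this bound, Bidaut-Véron and Véron [1] classified isolated singularities, and Zou [21] proved that entire solutions are radial. An upper bound is still assumed in the recent work [11]. For $p=2$ and a range of exponents above $q_*$, Dancer, Guo and Wei [6] constructed nonconstant solutions of (2).

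### New results

**Theorem A.** *Let $q_S<q<q_*$ and let $u$ be any solution in $B_1\setminus\{0\}$. Then either $u$ extends to a solution in $B_1$, or $|x|^\alpha u(x)\to K$ as $x\to0$.*

**Theorem B.** *Let $u$ be a solution in $\mathbb R^N\setminus\{0\}$. Assume one of the following:*

*(i) $q<q_*$, and for some $\theta>0$*
$$\liminf_{R\to\infty}\ R^\alpha\sup_{R<|x|<(1+\theta)R}u<\infty; \tag{3}$$

*(ii) $q_S<q<q_1$.*

*Then $u$ is radial and strictly decreasing about some point. If $q>q_S$, then either $u=K|x|^{-\alpha}$ or $u$ extends to a bounded solution in $\mathbb R^N$.*

The interval in (ii) is nonempty exactly when $p>N/2$. For $N=3$ and $p=2$ it is $(5,\infty)$. The theorem applies to entire solutions by restriction.

**Theorem C.** *(i) If $1<p<N$ and $q_0<q<q_*$, the only positive solution of (2) is $\omega\equiv K$.*

*(ii) If $1<p<N-1$ and $q=q_*$, the positive solutions of (2) are exactly the functions $K\rho_{\mathbf b}^{-\alpha}$, $\mathbf b\in\mathbb R^N$, where*
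$$\rho_{\mathbf b}(x)=\max\{x\cdot\xi:\ \xi\in\mathbb R^N,\ |\xi|^p\le1+p\,\mathbf b\cdot\xi\}.$$
*They are nonconstant for $\mathbf b\ne0$.*

Theorem B(i) contains the theorem of [12], and it assumes nothing at the origin. To my knowledge, Theorems A and B(ii) are new even for $p=2$. By Theorem C(ii), Theorems A and B(i) fail at $q=q_*$. Theorem A also fails at $q=q_S$, because of the Fowler solutions.

### Method and credit

We use a bounded-speed variant of Brock's continuous Steiner symmetrization [2, 3]; compare [5]. The variant that freezes high superlevel sets, and the sup-convolution proof of its energy inequality, appear in Xu–Yang [19]. Section 3 proves the quantitative form we need.

The main new step is Proposition 5. It bounds the rate of energy loss using only a bound for $u$ on one annulus, whatever $u$ does inside. Under a blow-up at scale $r$ this bound gains the factor $r^{\beta-(N-1)}$. Hence all blow-up limits are radial when $q<q_*$.

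Section 5 adapts Schoen's device of choosing a closest pair of peaks, and the doubling argument of [14]. Section 7 uses a vector field of the type in [16, 13].

## 2. Preliminaries

We use the following standard facts [15, 7, 17, 10].

* Bounded solutions satisfy interior Harnack and $C^{1,\epsilon}$ estimates. So a locally bounded sequence of solutions on a domain has a subsequence converging in $C^1_{\rm loc}$ to $0$ or to a solution.
* Solutions are real analytic where $\nabla u\neq0$.
* Supersolutions of $\Delta_pw=0$ satisfy the minimum principle, and the minimum of two of them is another one.
* A bounded solution extends across an isolated point.
* A closed countable set $\Sigma$ disconnects no domain and has zero $p$-capacity. Thus on any closed ball there are Lipschitz cutoffs $0\le\chi_j\le1$ vanishing near $\Sigma$, with $\chi_j\to1$ a.e. and $\int|\nabla\chi_j|^p\to0$.

The next three lemmas are essentially known. We include proofs for completeness.

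**Lemma 1.** *Let $u$ be a solution in $\Omega$ and let $q+1-p\le\sigma<q$. For Lipschitz $\zeta\ge0$ with compact support in $\Omega$,*
$$\int u^\sigma\zeta^{\alpha\sigma}\le C(p,q,\sigma)\int|\nabla\zeta|^{\alpha\sigma}.$$

*Proof.* Put $l=\alpha\sigma\ge p$ and test (1) with $u^{\sigma-q}\zeta^l$. Since $\sigma<q$, Young's inequality absorbs the gradient term and gives
$$\int u^\sigma\zeta^l\le C\int(u^\sigma\zeta^l)^{1-p/l}|\nabla\zeta|^p.$$
Now apply Hölder's inequality. ∎

A *profile* is a function $\phi$ on $(0,\infty)$ with $\phi>0$, $\phi'<0$ and
$$F'=r^{N-1}\phi^q,\qquad F=r^{N-1}|\phi'|^{p-1}. \tag{4}$$

**Lemma 2.** *Let $q>q_S$. Every profile satisfies $r^\alpha\phi\le C_0(N,p,q)$, and $r^\alpha\phi\to K$ as $r\to\infty$. Either $\phi=Kr^{-\alpha}$, or $r^\alpha\phi\to0$ as $r\to0$.*

*Proof.* By (4), $F\ge r^N\phi^q/N$. Hence $(\phi^{-(q+1-p)/(p-1)})'\ge cr^{1/(p-1)}$, and integration gives $r^\alpha\phi\le C_0$. Since $F$ increases, $|\phi'|\ge c|\phi'(r)|$ on $[r,2r]$. Therefore $r|\phi'(r)|\le C\phi(r)$.

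So $X=r^\alpha\phi$ and $Y=r^{-\kappa}F$ are bounded. As functions of $\log r$ they satisfy
$$\dot X=\alpha X-Y^{1/(p-1)},\qquad \dot Y=X^q-\kappa Y.$$
We have $\kappa-\alpha=N-\beta>0$. The function
$$H=\frac{Y^{p'}}{p'}+\frac{X^{q+1}}{q+1}-\alpha XY-\frac{(\kappa-\alpha)\alpha^{p-1}}pX^p$$
satisfies
$$\dot H=-(\kappa-\alpha)\big(\alpha X-Y^{1/(p-1)}\big)\big((\alpha X)^{p-1}-Y\big)\le0 .$$
An orbit in $\{X,Y\ge0\}$ on which $H$ is constant is therefore stationary. The stationary points are $(0,0)$, where $H=0$, and $(K,(\alpha K)^{p-1})$, where $H=\kappa\alpha^{p-1}K^p(\frac1{q+1}-\frac1p)<0$.

By Arzelà–Ascoli, translates of our orbit toward either end subconverge to orbits with constant $H$. Since limit sets are connected, the orbit converges to a stationary point at each end. If the two limits agree, $H$ is constant and $X\equiv K$. Otherwise $X$ goes from $0$ to $K$, because $H$ decreases. ∎

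**Lemma 3** (compare [19, Lemma 3.1]). *Let $q>q_0$. A solution in a punctured ball with $|x|^\alpha u\to0$ as $x\to0$ extends to a solution in the ball.*

*Proof.* If $w$ is radial and $-w'=\sum c_jr^{-a_j-1}$, with $c_j>0$ and $a_j\le\alpha$, then
$$-\Delta_pw=|w'|^{p-2}\sum c_j\big(N-p-(p-1)a_j\big)r^{-a_j-2}\ge\kappa|w'|^{p-1}/r .$$
Fix $0<\delta<p/q$, so that $\delta<\alpha$. Choose a small $r_0<1$ such that $u^{q+1-p}<\kappa\delta^{p-1}|x|^{-p}$ for $0<|x|\le r_0$.

Take $w=r^{-\delta}+\eta r^{-\alpha}$ with $\eta>0$. Then $u/w\to0$ at the origin. Suppose $u/w$ had an interior maximum $A$ in $B_{r_0}\setminus\{0\}$. At that point $\nabla u=A\nabla w\ne0$, and so
$$u^q\ge-\Delta_p(Aw)\ge\kappa\delta^{p-1}|x|^{-p}u^{p-1},$$
which is false. Hence the maximum lies on $\partial B_{r_0}$. Letting $\eta\to0$ gives $u\le C|x|^{-\delta}$.

Next take $w=A(2-r^{l})+\eta r^{-\alpha}$ with $l=(p-\delta q)/(p-1)>0$. Then $-\Delta_pw\ge\kappa(Al)^{p-1}r^{-\delta q}$. For large $A$, independent of $\eta$, comparison gives $u\le w$ in $B_{r_0}\setminus\{0\}$. Thus $u\le2A$, and $u$ extends. ∎

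## 3. Chords and a deformation

Fix orthonormal coordinates $x=(y,z)\in\mathbb R^{N-1}\times\mathbb R$. Throughout, $\psi:\mathbb R\to[0,1]$ is smooth and nondecreasing, and $E(v)=\frac1p\int|\nabla v|^p$.

A *chord* of a function $v$ at level $t>0$ is a segment $\{y\}\times[a,b]$ near which $v$ is $C^1$, such that
$$v(y,a)=v(y,b)=t,\qquad v(y,\cdot)>t\ \text{ on }(a,b),\qquad \partial_zv(y,a)>0>\partial_zv(y,b).$$
By the implicit function theorem, each chord belongs to a *family of chords*. This consists of a closed ball $G$ of parameters $(y,t)$ and endpoint functions $a,b\in C^1(G)$. By compactness, a family has a *margin* $\eta>0$, meaning that $v(y,\cdot)<t$ on $[a-3\eta,a)\cup(b,b+3\eta]$. If $v_k\to v$ in $C^1$ near these chords, then for large $k$ the function $v_k$ has a family over $G$, and its endpoints converge in $C^1(G)$.

Write $D=(\nabla_y,\partial_t)$ and $m=(a+b)/2$. At the endpoint $(y,a)$,
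$$\nabla v=\frac{(-\nabla_ya,1)}{\partial_ta},\qquad \frac{|\nabla v|^p}{p|\partial_zv|}=\ell(Da),\qquad \ell(\xi,\tau):=\frac{(1+|\xi|^2)^{p/2}}{p|\tau|^{p-1}}, \tag{5}$$
and likewise at $(y,b)$. The function $\ell$ is even. It is strictly convex on $\{\tau>0\}$, because there it equals $\frac\tau p|(\xi,1)/\tau|^p$, the function $|\cdot|^p$ is strictly convex, and $(\xi,\tau)\mapsto(\xi,1)/\tau$ is injective. Hence
$$\mathcal J:=Dm\cdot\big(\nabla\ell(Da)+\nabla\ell(Db)\big)=\tfrac12\big(Da-(-Db)\big)\cdot\big(\nabla\ell(Da)-\nabla\ell(-Db)\big)\ge0,$$
with equality exactly where $Dm=0$. For a given family we set
$$\mathcal D_\psi(v)=\int_G\psi'(m)\,\mathcal J\,dy\,dt .$$

Let $\Phi_s$ be the flow of $\dot m=-\psi(m)$. Put $a^s=a+\Phi_s(m)-m$, $b^s=b+\Phi_s(m)-m$ and
$$\Gamma(s)=\int_G\big[\ell(Da)+\ell(Db)-\ell(Da^s)-\ell(Db^s)\big]\,dy\,dt .$$
At $s=0$ we have $\partial_sDa^s=\partial_sDb^s=-\psi'(m)Dm$. Therefore
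$$\Gamma(s)=s\,\mathcal D_\psi(v)+o(s). \tag{6}$$

**Lemma 4.** *To each compactly supported Lipschitz $v\ge0$ and each $s>0$ one can assign a compactly supported Lipschitz $v^s\ge0$ with the following properties.*

*(a) $v^s(y,\cdot)$ depends only on $v(y,\cdot)$ and is equimeasurable with it. Moreover*
$$\min_{[z,z+s]}v(y,\cdot)\le v^s(y,z)\le\max_{[z,z+s]}v(y,\cdot).$$

*(b) If $\psi=0$ on $(-\infty,\lambda]$ and $\{v>T_0\}\subset\{z<\lambda\}$ for some $T_0>0$, then $v^s=v$ on $\{v>T_0\}$.*

*(c) For any family of chords of $v$, we have $E(v)-E(v^s)\ge\Gamma(s)$ for $0<s<s_0$. Here $s_0$ depends only on $\psi,G,a,b$ and the margin.*

*Proof.* **Sets.** Let $A\subset\mathbb R$ be a finite union of compact intervals. Translate each component so that its midpoint follows $\Phi_s$. When components touch, merge them and continue with the new midpoint. There are finitely many mergers. The resulting set $A_s$ satisfies $|A_s|=|A|$ and $A_s\subset A+[-s,0]$. Parts of $A$ at distance greater than $s$ evolve independently up to time $s$. For $r\ge0$,
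$$A+[-r,r]\subset B\quad\Longrightarrow\quad A_s+[-r,r]\subset B_s. \tag{7}$$
Indeed, for intervals $I,J$ with midpoints $m_I,m_J$, the inclusion $I+[-r,r]\subset J$ says that $|m_I-m_J|\le\frac12(|J|-|I|)-r$. The flow preserves this because $\psi$ is nondecreasing. Apply this to the components between consecutive merger times.

For a bounded open set $O$, let $O_s=\bigcup_{A\subset O}A_s$, with $A$ as above. By (7) with $r=0$, it suffices to take the union along one increasing exhaustion. So the properties above persist, and $O\mapsto O_s$ commutes with increasing unions.

**Functions.** We may therefore define $v^s\ge0$ by
$$\{v^s(y,\cdot)>t\}=\{v(y,\cdot)>t\}_s\qquad(t>0).$$
Then (a) and (b) follow. For the lower bound in (a), note that $z\in[z,z+s]_s$.

For two functions $v,w$, fixed $y,y'$, and $r,c\ge0$, consider the statement
$$v(y',z+\tau)\le w(y,z)+c\quad\text{for all }z\in\mathbb R,\ |\tau|\le r. \tag{8}$$
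It is equivalent to $\{v(y',\cdot)>t+c\}+[-r,r]\subset\{w(y,\cdot)>t\}$ for all $t>0$. By (7), it passes from $(v,w)$ to $(v^s,w^s)$. Taking $w=v$ and $c=\operatorname{Lip}(v)\sqrt{|y-y'|^2+r^2}$ shows that $v^s$ is Lipschitz.

**Energy.** For compactly supported Lipschitz $w\ge0$ and $0<h\le1$, put
$$Q_hw(x)=\max_\xi\big\{w(x+h\xi)-h|\xi|^{p'}/p'\big\}.$$
The maximizers are bounded in terms of $\operatorname{Lip}(w)$. Thus $Q_hw$ is Lipschitz, is supported in a fixed ball, and satisfies $0\le Q_hw-w\le Ch$. Also
$$Q_hw=w+\tfrac hp|\nabla w|^p+o(h) \tag{9}$$
at each point of differentiability, and locally uniformly where $w$ is $C^1$. In particular $\int Q_hw=\int w+hE(w)+o(h)$.

Statement (8) holds with $w=Q_hv$, $y'=y+h\xi'$, $r=h|\xi_N|$ and $c=h|\xi|^{p'}/p'$, for every $\xi=(\xi',\xi_N)$. Hence $Q_h(v^s)\le(Q_hv)^s$. By equimeasurability and the layer-cake formula,
$$E(v)-E(v^s)=\lim_{h\to0}\frac1h\iint\Big|\{(Q_hv)^s(y,\cdot)>t\}\setminus\{Q_h(v^s)(y,\cdot)>t\}\Big|\,dy\,dt. \tag{10}$$

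Take $s<\eta$ so small that $\partial_ta^s>0>\partial_tb^s$ on $G$. Because of the margin, $(a^s,b^s)$ is a component of $\{v^s(y,\cdot)>t\}$ for each $(y,t)\in G$. So $v^s(y,a^s)=v^s(y,b^s)=t$.

Fix $(y,t)$ in the interior of $G$. By the inverse function theorem, $v^s$ is $C^1$ near these two endpoints, and (5) holds for it. By (5) and (9), the set $\{Q_hv(y,\cdot)>t\}$ contains an interval with endpoints $a-h\ell(Da)+o(h)$ and $b+h\ell(Db)+o(h)$. So $\{(Q_hv)^s(y,\cdot)>t\}$ contains an interval of length
$$b-a+h\big(\ell(Da)+\ell(Db)\big)+o(h)$$
whose endpoints tend to $a^s$ and $b^s$. By (5) and (9) for $v^s$, the part of this interval where $Q_h(v^s)>t$ has length at most
$$b-a+h\big(\ell(Da^s)+\ell(Db^s)\big)+o(h).$$
Restricting (10) to $G$ and applying Fatou's lemma gives (c). ∎

## 4. A uniform estimate and the symmetry of blow-ups

For $\theta,M>0$, let $\mathcal S(\theta,M)$ be the set of solutions in $B_{1+\theta}\setminus\{0\}$ with $u\le M$ on $\{1<|x|<1+\theta\}$. It includes solutions that are also defined at the origin.

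**Proposition 5.** *Let $u\in\mathcal S(\theta,M)$, and let $\psi=0$ on $(-\infty,\lambda]$ for some $\lambda>0$. For every family of chords of $u$ in $B_1\setminus\{0\}$,*
$$\mathcal D_\psi(u)\le C(N,p,q,\theta,M).$$

The constant does not depend on $\lambda$, on $\psi$, or on the size of $u$ in $B_1$.

*Proof.* **Step 1: outer cutoff.** Let $\gamma=\frac{N-p}{p-1}$ and $w=A\big(|x|^{-\gamma}-(1+\theta/2)^{-\gamma}\big)$. Choose $A$ so that $w=M$ on $|x|=1+\theta/4$. Define $\bar u=u$ for $0<|x|\le1$, $\bar u=\min(u,w)_+$ for $1<|x|<1+\theta$, and $\bar u=0$ for $|x|\ge1+\theta$.

Then $\bar u=u$ inside the shell $\mathcal A=\{1+\theta/4\le|x|\le1+\theta/2\}$, and $\bar u=0$ outside it. Interior estimates give $|\nabla\bar u|\le C$ within distance $\theta/8$ of $\mathcal A$. On $\{1<|x|<1+\theta\}$,
$$\Delta_p\bar u=\Delta_p\min(u,w)-\Delta_p\min(w,0),$$
as one sees by comparing gradients on $\{w>0\}$ and on $\{w<0\}$. Both minima are supersolutions, so their $p$-Laplacians are nonpositive measures. Testing with a cutoff and using the gradient bounds shows that these measures have mass at most $C$ on $\mathcal A$. Therefore
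$$-\Delta_p\bar u=\bar u^q+\nu\ \text{ in }\mathbb R^N\setminus\{0\},\qquad\operatorname{supp}\nu\subset\mathcal A,\qquad|\nu|(\mathcal A)\le C. \tag{11}$$

**Step 2: inner cutoff.** Choose $T_0$ larger than the values of $\bar u$ on $\{|x|\ge\lambda\}$ and near the chords. Put $T=T_0+1$ and $v=\min(\bar u,T)$. Let $\chi_j(x)=\chi(jx)$, where $0\le\chi\le1$ is smooth, vanishes on $B_{1/2}$, and equals $1$ outside $B_1$.

For a cutoff $\zeta$ supported in $B_1\setminus\{0\}$, testing (1) with $\zeta^p(T-u)_+$ gives
$$\int\zeta^p|\nabla v|^p\le(pT)^p\int|\nabla\zeta|^p.$$
Taking $\zeta=\chi_j$ near the origin shows that $\nabla v\in L^p$. Hence the Lipschitz functions $v_j=T-\chi_j(T-v)$ satisfy $\nabla v_j\to\nabla v$ in $L^p$.

For large $j$, the function $v_j$ has the given family of chords, with a margin independent of $j$, and $\{v_j>T_0\}\subset B_\lambda$. By Lemma 4(b), $\varphi_j=v_j^s-v_j$ vanishes on the open set $\{v_j>T_0\}$. This set contains the origin and $\{\bar u\ge T\}$. So $\varphi_j$ is an admissible test function in (11), and $\bar u=v$ near its support. By Lemma 4(a), $|\varphi_j|\le Cs$ on $\mathcal A$ when $s<\theta/8$.

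Fix a small $s$. Lemma 4(c), convexity of $E$ at $v$, and (11) give, as $j\to\infty$,
$$\Gamma(s)\le E(v_j)-E(v_j^s)\le-\int|\nabla v|^{p-2}\nabla v\cdot\nabla\varphi_j+o(1)\le-\int v^q\varphi_j+Cs+o(1).$$
On each vertical line with $y\neq0$, the function $v_j^s$ is eventually independent of $j$. Call its limit $v^s$. By dominated convergence,
$$\Gamma(s)\le Cs-\int v^q(v^s-v). \tag{12}$$

**Step 3: the last term.** By equimeasurability, $\int(v^s)^{q+1}=\int v^{q+1}$. Let $\varpi$ be the modulus of continuity of $t^q$ on $[0,T]$. Then
$$\Big|\int v^q(v^s-v)\Big|\le\int\varpi(|v^s-v|)\,|v^s-v| .$$
By Lemma 4(a), $|v^s-v|(y,z)\le\int_z^{z+s}|\partial_zv(y,\cdot)|$. Fix $\epsilon>0$. The region $|y|>\epsilon$ contributes $o(s)$, since $\nabla v$ is bounded there. The region $|y|\le\epsilon$ contributes at most $s\,\varpi(T)\int_{|y|\le\epsilon}|\nabla v|$. As $\epsilon$ is arbitrary, the integral in (12) is $o(s)$. The proposition follows from (6). ∎

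From now on we consider rescalings
$$U_k(x)=r_k^\alpha u_k(x_k+r_kx),\qquad u_k\in\mathcal S(\theta,M),\quad x_k\to0,\quad 0<r_k\le1, \tag{13}$$
with $\theta$ and $M$ fixed. They again satisfy (1).

**Proposition 6.** *Let $q<q_*$ and $r_k\to0$. Suppose that $U_k$ converges in $C^1_{\rm loc}(\mathbb R^N\setminus\Sigma)$ to a solution $U$, where $\Sigma$ is closed and countable. Then there are a point $c$ and a profile $\phi$ such that $U(x)=\phi(|x-c|)$ outside $\Sigma\cup\{c\}$.*

*Proof.* Pass to a subsequence along which $-x_k/r_k$ converges or tends to infinity. In the first case add its limit to $\Sigma$. By continuity, this does not affect the conclusion. All chords of $U$ below avoid $\Sigma$.

**Step 1: $Dm=0$ for every family of chords of $U$, in every direction.** Write $x_k=(y_k,z_k)$. We may assume that $-z_k/r_k\to z_\infty\in[-\infty,\infty]$. Take a real number $\lambda>z_\infty$, and choose $\psi$ with $\psi=0$ on $(-\infty,\lambda]$ and $\psi'>0$ on $(\lambda,\infty)$. The function $\psi_k(z)=\psi((z-z_k)/r_k)$ vanishes for $z\le z_k+r_k\lambda$, and this threshold is positive for large $k$.

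The family of $U$ gives families of $U_k$, and hence families of $u_k$ in $B_1\setminus\{0\}$. In passing from $u_k$ to $U_k$, the factors $\psi'$, $\mathcal J$ and $dy\,dt$ are multiplied by $r_k$, $r_k^{(\alpha+1)(p-1)}$ and $r_k^{\alpha-(N-1)}$ respectively. By Proposition 5,
$$\mathcal D_\psi(U_k)=r_k^{\beta-(N-1)}\mathcal D_{\psi_k}(u_k)\le Cr_k^{\beta-(N-1)}\to0 .$$
So $\mathcal D_\psi(U)=0$, and $Dm=0$ wherever $m>z_\infty$. Reversing the $z$-axis gives the same conclusion where $m<z_\infty$. Thus $m$ is constant on the open set $\{Dm\neq0\}$, which must be empty.

By (5), the gradients of $U$ at the two ends of any chord are therefore mirror images in the hyperplane orthogonal to the chord. This is Brock's local symmetry condition.

**Step 2: a chord exists.** Fix $x_0\notin\Sigma$. Lemma 1 with $\sigma=q+1-p$, together with the capacity cutoffs, gives
$$\int_{B_R(x_0)}U^{q+1-p}\le CR^{N-p}.$$
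So $\{U\ge U(x_0)\}$ has density zero at infinity.

All but countably many lines through $x_0$ miss $\Sigma$. On one of these lines, $U$ takes values below $U(x_0)$ on both sides of $x_0$; otherwise the density would be at least $\frac12$. By Sard's theorem in one variable, choose a regular value $t$ of $U$ on this line, slightly below $U(x_0)$. The component of $\{U>t\}$ on the line that contains $x_0$ gives a chord.

**Step 3: $U$ is radial on an open set.** For $x$ near the first endpoint of this chord and a unit vector $e$ near its direction, there is a chord $[x,x+Le]$, with $L=L(x,e)$ smooth. Let $\mathbf n=\nabla U(x)/|\nabla U(x)|$, so that $\mathbf n\cdot e>0$. By Step 1,
$$\nabla U(x+Le)=-|\nabla U(x)|\,\vartheta,\qquad\vartheta=2(\mathbf n\cdot e)e-\mathbf n .$$
Differentiating $U(x+Le)=U(x)$ in a direction $\dot e\perp e$ gives $\dot L\,(\mathbf n\cdot e)=L\,(\mathbf n\cdot\dot e)$. Hence $L=2R(x)\,\mathbf n\cdot e$ with $R>0$ smooth. With $c(x)=x+R(x)\mathbf n$, the far endpoint is $c(x)+R(x)\vartheta$.

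The map $e\mapsto\vartheta$ is a local diffeomorphism of the sphere, with inverse $e=(\vartheta+\mathbf n)/|\vartheta+\mathbf n|$. So $U(c(x)+R(x)\vartheta)=U(x)$ on an open set of pairs $(x,\vartheta)$. Differentiating in $x_i$ gives
$$-|\nabla U(x)|\,\big(\vartheta\cdot\partial_ic+\partial_iR\big)=\partial_iU(x).$$
Since $\vartheta$ ranges over an open subset of the sphere, $\partial_ic=0$ and $\nabla R\ne0$. The far endpoints thus fill an open set on which $\nabla U$ points toward the fixed point $c$. So $U=\phi(|\cdot-c|)$ with $\phi'<0$ on some open set.

**Step 4: continuation.** Extend $\phi$ as a solution of (4) to the maximal interval $(R_1,R_2)\subset(0,\infty)$ on which $\phi>0$ and $F>0$. Consider the connected set $\{R_1<|x-c|<R_2\}\setminus\Sigma$. In it, the interior of $\{U=\phi(|\cdot-c|)\}$ is nonempty. This interior is also relatively closed, because at a limit point $\nabla U\neq0$ and both functions are analytic nearby. So the two functions agree on the whole set.

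If $R_2<\infty$, then $F$ has a finite positive limit at $R_2$. So does $\phi$, because $U>0$ on $\partial B_{R_2}(c)\setminus\Sigma$. This contradicts maximality.

If $R_1>0$, then $F$ and hence $\phi$ are bounded near $R_1$, so maximality forces $F(R_1+)=0$. Thus $\nabla U=0$ on $\partial B_{R_1}(c)\setminus\Sigma$. The proof of Lemma 1 then applies on $B_{R_1}(c)$ with the capacity cutoffs $\zeta=\chi_j$, since the boundary term vanishes. It gives
$$\int_{B_{R_1}(c)}U^{q+1-p}\chi_j^p\le C\int|\nabla\chi_j|^p\to0,$$
which is absurd. Hence $(R_1,R_2)=(0,\infty)$. ∎

**Proof of Theorem B(i).** By (3), there are $R_k\to\infty$ and $M$ such that $u_k=R_k^\alpha u(R_k\,\cdot)\in\mathcal S(\theta,M)$. With $x_k=0$ and $r_k=1/R_k$ we have $U_k=u$. Proposition 6 gives $u=\phi(|\cdot-c|)$. If $c\ne0$, this formula extends $u$ across the origin. If $c=0$ and $q>q_S$, apply Lemmas 2 and 3. ∎

**Proof of Theorem C(i).** The function $|x|^{-\alpha}\omega(x/|x|)$ satisfies (3) and is unbounded at the origin. So it is radial about the origin, and (2) gives $\omega\equiv K$. ∎

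## 5. Proof of Theorem A

In this section $q_S<q<q_*$. Fix $\Lambda>2^\alpha C_0$, with $C_0$ from Lemma 2. Two distinct points $x,x'$ form a *separated pair* for $u$ if
$$\min\{u(x),u(x')\}\ge\Lambda|x-x'|^{-\alpha}.$$
This notion is invariant under (13). Suppose that $u$ is continuous on a closed ball containing no separated pair, and that $\xi$ is a maximum point of $u$ on that ball. Then
$$u(x)\le\min\{u(\xi),\Lambda|x-\xi|^{-\alpha}\}\quad\text{on the ball}. \tag{14}$$

**Lemma 7.** *Suppose the functions (13) are solutions in $B_\eta$, with $U_k\le\min\{U_k(0),\Lambda|x|^{-\alpha}\}$ and $U_k(0)\to\infty$. If $U_k\to U$ locally uniformly in $B_\eta\setminus\{0\}$, then $U$ is unbounded near $0$.*

*Proof.* Put $w_k(r)=r^\alpha\max_{|x|=r}U_k$ and $s_k=U_k(0)^{-1/\alpha}\to0$. The Harnack inequality for $s_k^\alpha U_k(s_k\,\cdot)$ gives $w_k(s_k)\ge c_1>0$. Fix $0<\epsilon<\min(c_1,K)$.

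If $U$ is bounded near $0$, choose $r_0<\eta$ with $r_0^\alpha\sup_{0<|x|\le r_0}U<\epsilon$. For large $k$ there is a largest $t_k\in(s_k,r_0)$ with $w_k(t_k)=\epsilon$, and $t_k\to0$.

The functions $t_k^\alpha U_k(t_k\,\cdot)$ have the form (13) with scales $r_kt_k\to0$. They are bounded by $\Lambda|x|^{-\alpha}$ on expanding balls. So a subsequence converges in $C^1_{\rm loc}(\mathbb R^N\setminus\{0\})$ to a limit $V$, with
$$\max_{|x|=1}V=\epsilon,\qquad |x|^\alpha V\le\epsilon\ \text{ for }|x|\ge1.$$
But Proposition 6 and Lemma 2 give $|x|^\alpha V\to K>\epsilon$ at infinity, a contradiction. ∎

**Lemma 8.** *Let $r_k\to0$ in (13), and let $Z=\emptyset$ or $Z=\{0\}$. Suppose that each point of $\mathbb R^N\setminus Z$ is the centre of a closed ball on which, for large $k$, $U_k$ is a solution without separated pairs. Then along a subsequence one of the following holds:*

* *$U_k\to0$ locally uniformly in $\mathbb R^N\setminus Z$;*
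* *$U_k\to\phi(|\cdot-c|)$ locally uniformly in $\mathbb R^N\setminus(Z\cup\{c\})$, for a point $c$ and a profile $\phi$.*

*Proof.* Cover $\mathbb R^N\setminus Z$ by the interiors of countably many such balls, chosen disjoint from $Z$. Pass to a diagonal subsequence such that, in each ball, maximum points $\xi_k$ converge and $U_k(\xi_k)$ is bounded or tends to infinity. Let $\Sigma'$ consist of those limits $\xi=\lim\xi_k$ that are interior to their ball and have $U_k(\xi_k)\to\infty$.

By (14), the interior of each ball contains at most one point of $\Sigma'$. So $\Sigma=Z\cup\Sigma'$ is closed and countable. Again by (14), $U_k$ is locally bounded outside $\Sigma$. A subsequence therefore converges there to a limit $U$. By Proposition 6, $U=0$ or $U=\phi(|\cdot-c|)$.

Lemma 7, applied after recentring at $\xi_k$, shows that $U$ is unbounded near each point of $\Sigma'$. Thus $\Sigma'=\emptyset$ in the first case and $\Sigma'\subset\{c\}$ in the second. ∎

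**Lemma 9.** *There is no sequence $u_k\in\mathcal S(\theta,M)$ with separated pairs $(x_k,x_k')$ such that $x_k\to0$, $d_k=|x_k-x_k'|\to0$, and $u_k$ is a solution in $B_{R_kd_k}(x_k)$ with $R_k\to\infty$.*

*Proof.* Suppose there is one. Decrease $R_k$ so that $R_kd_k\to0$, keeping $R_k\to\infty$, and put $L_k=R_k/4$.

Start from $(x_k,x_k')$ and repeat the following step. Let $(x,x')$ be the current pair and $d=|x-x'|$. If there is a separated pair $(\tilde x,\tilde x')$ with $|\tilde x-x|\le L_kd$ and $|\tilde x-\tilde x'|\le d/2$, pass to it. The first points stay in $\overline B_{2L_kd_k}(x_k)$, where $u_k$ is bounded. Since $u_k(x)\ge\Lambda d^{-\alpha}$, the process stops.

Rescale as in (13), centring at the first point of the final pair and using its length as $r_k$. Then $U_k$ is a solution in $B_{L_k}$ and has no separated pair of length at most $\frac12$ there. Moreover $U_k(0)\ge\Lambda$ and $U_k(e_k)\ge\Lambda$ for some unit vectors $e_k$, which we may assume converge to $e$.

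Apply Lemma 8 with $Z=\emptyset$. The limit is not zero, so it is $\phi(|\cdot-c|)$. One of the points $0,e$ is at distance at least $\frac12$ from $c$. Hence $\Lambda\le\phi(\frac12)\le2^\alpha C_0$, a contradiction. ∎

**Proof of Theorem A.** After a dilation, $u\in\mathcal S(1,M)$ for some $M$. By Lemma 9 with $u_k=u$, there is $\delta>0$ such that every separated pair with $|x|<\delta$ satisfies $|x-x'|\ge\delta|x|$. So Lemma 8, with $Z=\{0\}$, applies to $r_k^\alpha u(r_k\,\cdot)$ for every sequence $r_k\to0$.

Put $W(r)=r^\alpha\min_{|x|=r}u$. Along a subsequence given by Lemma 8, $W(r_kr)$ converges locally uniformly in $r>0$ to
$$W_\infty\equiv0\qquad\text{or}\qquad W_\infty(r)=r^\alpha\phi(r+|c|),$$
respectively. A centre $c\ne0$ does not affect this convergence. Indeed, the minimum principle gives $U_k\ge\phi(|c|/2)-o(1)$ on $B_{|c|/2}(c)$, and $\phi(|c|/2)>\phi(r+|c|)$.

If every limit equals $K|x|^{-\alpha}$, then $|x|^\alpha u\to K$ and we are done. Otherwise Lemma 2 shows that some $W_\infty$ tends to $0$ as $r\to0$. Hence $\liminf_{r\to0}W=0$.

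Suppose that $\limsup_{r\to0}W>0$, and fix $0<\epsilon<\min(K,\limsup_{r\to0} W)$. Take $R_k\to0$ with $W(R_k)\to0$. Let $r_k$ be the largest radius below $R_k$ with $W(r_k)=\epsilon$. A corresponding limit has $W_\infty(1)=\epsilon$, so $W_\infty>0$ everywhere. This forces $R_k/r_k\to\infty$, and hence $W_\infty\le\epsilon$ on $[1,\infty)$. But $W_\infty\to K$ at infinity by Lemma 2, a contradiction.

So $W\to0$, and every limit in Lemma 8 is zero. Thus $|x|^\alpha u\to0$, and Lemma 3 removes the singularity. ∎

## 6. Proof of Theorem B(ii)

Let $q_S<q<q_1$, and note that $q_1\le q_*$. We show that (3) holds automatically. Since $\kappa<1$, we can fix $\sigma\in[q+1-p,q)$ with
$$\tau:=N-\alpha\sigma<1 .$$
Put $\mu(\Omega)=\int_\Omega u^\sigma$. The quantity $r^{-\tau}\mu(B_r(x))$ is scale invariant.

**Step 1.** *If $u_k\in\mathcal S(\theta,M)$ are solutions in the whole ball $B_{1+\theta}$ and $\int_{B_1}u_k^\sigma\to0$, then $u_k(0)\to0$.*

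Suppose instead that $u_k(0)\ge c>0$ along a subsequence. By Lemma 9, some ball $\overline B_\eta\subset B_1$ contains no separated pair for large $k$. Let $\xi_k$ be a maximum point of $u_k$ on this ball, and assume $\xi_k\to\xi$.

By the integral condition, $u_k\to0$ locally uniformly wherever it is locally bounded. By (14), this includes $B_\eta\setminus\{\xi\}$. So $\xi=0$ and $u_k(\xi_k)\to\infty$. This contradicts Lemma 7, applied with $x_k=\xi_k$ and $r_k=1$.

**Step 2: a dichotomy.** For an integer $J\ge1$, put $\delta=1/(16J)$ and
$$A_j=\{\tfrac14+4j\delta<|x|<\tfrac14+(4j+2)\delta\},\qquad0\le j<J .$$
Call $B_r(x)$ *$J$-shielded* if $u\le(\delta r)^{-\alpha}$ on one of the annuli $x+rA_j$. In that case the inner radius $r'\in[r/4,r/2]$ of that annulus satisfies
$$(r')^\alpha u(x+r'\xi)\le\delta^{-\alpha}\quad\text{for }1<|\xi|<1+4\delta. \tag{15}$$

If the ball is not $J$-shielded, each of the $J$ annuli contains a point where $u>(\delta r)^{-\alpha}$. The balls of radius $\delta r$ about these points are disjoint and lie in $\mathcal R=\{r/8<|\cdot-x|<3r/4\}$. So one of these points, $x'$, satisfies
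$$u(x')>(\delta r)^{-\alpha},\qquad B_{\delta r}(x')\subset\mathcal R,\qquad\frac{\mu(B_{\delta r}(x'))}{(\delta r)^\tau}\le16\,\delta^{1-\tau}\,\frac{\mu(\mathcal R)}{r^\tau}. \tag{16}$$

**Step 3: small mass gives a pointwise bound.** Fix $J$ with $16\delta^{1-\tau}\le1$. For $\epsilon>0$, call a ball $B_r(x)\subset\mathbb R^N\setminus\{0\}$ *bad* if
$$\mu(B_r(x))\le\epsilon r^\tau\qquad\text{and}\qquad u(x)>r^{-\alpha}.$$
By (15) and Step 1, applied in $\mathcal S(4\delta,\delta^{-\alpha})$, we can fix $\epsilon$ so that no bad ball is $J$-shielded.

By (16), each bad ball $B_r(x)$ then yields a bad ball of radius $\delta r$ inside $B_{3r/4}(x)$. Iterating would make $u$ unbounded on $\overline B_{3r/4}(x)$. So there are no bad balls.

**Step 4.** By Lemma 1, $\mu(\{R/8<|x|<3R/4\})\le C_1R^\tau$ for all $R>0$. Keep $\epsilon$ fixed, and choose a new $J$ so large that $16\delta^{1-\tau}C_1\le\epsilon$. If $B_R(0)$ were not $J$-shielded, (16) would produce a bad ball. So every $B_R(0)$ is $J$-shielded, and (15) gives (3). Theorem B(i) completes the proof. ∎

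## 7. Proof of Theorem C(ii)

Let $n=N-1>p$ and $q=q_*$. Then $n\geq2$, $\alpha=(n-p)/p$ and $\kappa=n/p$. Write a positive function that is homogeneous of degree $-\alpha$ as $u=K\rho^{-\alpha}$, where $\rho$ is homogeneous of degree one. Since $x\cdot\nabla\rho=\rho>0$, homogeneous solutions have no critical points and are smooth. With $A=|\nabla\rho|^{p-2}\nabla\rho$, equation (1) becomes
$$\operatorname{div}A=n\Theta,\qquad\text{where}\quad\rho\,\Theta=\frac{|\nabla\rho|^p}{p'}+\frac1p. \tag{17}$$

**The functions $\rho_{\mathbf b}$ solve (17).** The set $\mathcal C_{\mathbf b}=\{|\xi|^p\le1+p\,\mathbf b\cdot\xi\}$ is compact and convex, and contains $0$ in its interior. Its boundary is smooth and positively curved. So its support function $\rho_{\mathbf b}$ is positive and smooth away from $0$.

The point $\xi=\nabla\rho_{\mathbf b}(x)$ is the point of $\partial\mathcal C_{\mathbf b}$ with outer normal direction $x$. This means that $A-\mathbf b=\Theta x$ for some function $\Theta>0$, homogeneous of degree $-1$. Hence $\operatorname{div}A=n\Theta$, and
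$$\rho_{\mathbf b}\Theta=(A-\mathbf b)\cdot\xi=|\xi|^p-\frac{|\xi|^p-1}p=\frac{|\xi|^p}{p'}+\frac1p .$$
This is (17). The set $\mathcal C_{\mathbf b}$ is a ball centred at $0$ only when $\mathbf b=0$. So $\rho_{\mathbf b}$ is nonconstant on the sphere for $\mathbf b\ne0$.

**There are no other solutions.** Let $\rho$ solve (17), and put $P=(\partial_jA_i)_{ij}$. Differentiating the second identity in (17) gives
$$\rho\nabla\Theta=(P^T-\Theta I)\nabla\rho.$$
The first identity gives
$$\operatorname{div}(PA-\Theta A)=\operatorname{tr}P^2-n\Theta^2+(n-1)A\cdot\nabla\Theta .$$
Combining the two,
$$\operatorname{div}\big(\rho^{1-n}(PA-\Theta A)\big)=\rho^{1-n}\big(\operatorname{tr}P^2-n\Theta^2\big). \tag{18}$$
The field on the left is homogeneous of degree $1-N$, so it has the same flux through every centred sphere. Hence the right side has integral zero over every centred annulus.

The matrix $P$ is the product of a positive definite matrix and the symmetric matrix $\nabla^2\rho$. So it is diagonalizable over $\mathbb R$. By homogeneity $Px=0$, and the other $n$ eigenvalues sum to $n\Theta$. Thus $\operatorname{tr}P^2\ge n\Theta^2$, and (18) forces equality everywhere. These $n$ eigenvalues therefore all equal $\Theta$, and $P-\Theta I$ has range $\mathbb Rx$.

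It follows that $V=A-\Theta x$ satisfies $\partial_jV_i=x_ig_j$ for a smooth vector field $g$. Contract the identity $\partial_k\partial_jV_i=\partial_j\partial_kV_i$ in $i$ with a vector $e\perp x$. This gives $e_kg_j=e_jg_k$, so $g$ is parallel to every nonzero $e\perp x$. Since $n\ge2$, we get $g=0$.

Therefore $A=\mathbf b+\Theta x$ for a constant vector $\mathbf b$. Taking the scalar product with $\xi=\nabla\rho$ and using (17) gives $|\xi|^p=1+p\,\mathbf b\cdot\xi$. So $\xi\in\partial\mathcal C_{\mathbf b}$, and $x=(A-\mathbf b)/\Theta$ is an outer normal there. Hence $\rho(x)=x\cdot\xi=\rho_{\mathbf b}(x)$. ∎
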